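# Removable sets for Lipschitz harmonic functions in Heisenberg groups: flat tangents and a non-removable purely unrectifiable set

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chousionis and Mattila constructed self-similar subsets of the Heisenberg group $\mathbb H^n$ that have positive measure in the critical dimension and are removable for Lipschitz harmonic functions. We determine exactly which self-similar subsets of $\mathbb H^n$ are removable, with no separation condition. More generally, a non-removable set of finite measure and almost everywhere positive lower density has vertical hyperplanes as tangents on a set of positive measure. The density hypothesis cannot be dropped: every non-abelian Carnot group contains a purely unrectifiable compact set of finite measure that is not removable. So the Euclidean theorem of David–Mattila and Nazarov–Tolsa–Volberg fails in all these groups.

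## 1. Introduction

Let $G$ be a Carnot group of homogeneous dimension $Q\ge3$, with dilations $\delta_r$, horizontal gradient $\nabla=(X_1,\dots,X_m)$, sub-Laplacian $\Delta=\sum X_i^2$ and Carnot–Carathéodory distance $d$. Throughout,
$$s=Q-1.$$
A compact set $E$ is *removable* if every Lipschitz function on an open set $D\supset E$ that is harmonic ($\Delta u=0$) in $D\setminus E$ is harmonic in $D$.

For $a\in\mathbb R^m$ let $\ell_a(p)$ be the scalar product of $a$ with the horizontal coordinates of $p$. A *vertical hyperplane* is a level set of some $\ell_a$ with $a\ne0$. The *Riesz transform* is the singular integral with kernel
$$K(p,q)=(\nabla\Gamma)(q^{-1}p),$$
where $\Gamma$ is the fundamental solution of $-\Delta$.

### Previous results

In Euclidean space, a compact set with $\mathcal H^s(E)<\infty$ is removable if and only if it is purely unrectifiable. This is due to David and Mattila [DM] in the plane and to Nazarov, Tolsa and Volberg [NTV] in general. Earlier, Mattila and Paramonov [MP] had obtained flat tangents under a lower density assumption.

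In Carnot groups, the best results I know of are the following.

* Sets with $\mathcal H^s(E)=0$ are removable, sets with $\dim E>s$ are not, and certain specially constructed separated self-similar sets with $0<\mathcal H^s(E)<\infty$ are removable. This is due to Chousionis and Mattila [CM] in $\mathbb H^n$, and to Chousionis, Magnani and Tyson [CMT] in general.
* These examples rest on a criterion that requires checking that an integral over the set is nonzero. Chousionis and Urbański [CU] extended the criterion to the open set condition.
* Suppose that $\mu\neq0$, $\mu(B(p,r))\le Cr^s$, $\operatorname{spt}\mu$ has locally finite $\mathcal H^s$ measure, and the Riesz transform is bounded on $L^2(\mu)$. Then $\operatorname{spt}\mu$ is not removable. See Chousionis, Fässler and Orponen [CFO] for $\mathbb H^1$, and Chousionis, Li and Zhang [CLZ, Theorem 1.3] in general.
* In step two, closed subsets of positive measure of vertical hyperplanes, and of suitable intrinsic $C^{1,\alpha}$ graphs, are not removable [CM, CFO, CLZ]. However, the Riesz transform can be unbounded on intrinsic Lipschitz graphs in $\mathbb H^1$ [CLY].

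Whether boundedness of the Heisenberg Riesz transform forces flat tangents was left open in [CM, Section 5] and again in [CFO, Section 2].

### New results

Write $\Theta_*(E,x)=\liminf_{r\to0}r^{-s}\mathcal H^s(E\cap B(x,r))$. Call $x\in E$ a *flat point* if, for some $r_j\to0$, the restrictions of $\mathcal H^s$ to $\delta_{1/r_j}(x^{-1}E)$ converge weakly to a positive multiple of Lebesgue measure on a vertical hyperplane through $0$. Call $E$ *uniformly disconnected* if there is $\eta>0$ such that no two distinct points $p,q\in E$ are joined by a finite chain in $E$ with steps at most $\eta\, d(p,q)$.

**Theorem A.** *Let $E\subset G$ be compact, with $\mathcal H^s(E)<\infty$ and $\Theta_*(E,x)>0$ for $\mathcal H^s$-almost every $x\in E$. Then $E$ is removable in each of the following cases:*

1. *$E$ is uniformly disconnected;*
2. *$G=\mathbb H^n$ and the flat points of $E$ form an $\mathcal H^s$-null set.*

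A *similarity* is a composition of left translations, dilations and isometric automorphisms. A *self-similar set* is the attractor of finitely many contracting similarities. It is *separated* if its first-level pieces are disjoint.

**Corollary B.** *A self-similar set $E\subset\mathbb H^n$ is non-removable if and only if either $\dim E>s$, or $E$ lies in a vertical hyperplane and $\mathcal H^s(E)>0$. In any Carnot group with $Q\geq 3$, every separated self-similar set of dimension $s$ is removable.*

This contains the examples of [CM, CMT]. The next corollary answers the question on tangents.

**Corollary C.** *Let $\mu$ be an $s$-Ahlfors regular measure on $\mathbb H^n$ whose Riesz transform is bounded on $L^2(\mu)$. Then $\mu$-almost every point of $\operatorname{spt}\mu$ is flat.*

In Euclidean space the density hypothesis in Theorem A is unnecessary, by [DM, NTV]. In $\mathbb H^n$ it is necessary.

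**Theorem D.** *Every non-abelian Carnot group contains a non-removable compact set $E$ such that*
$$0<\mathcal H^s(E)<\infty,\qquad \Theta_*(E,x)=0\quad\text{for $\mathcal H^s$-almost every }x\in E.$$
*Moreover, $\mathcal H^s(E\cap F)=0$ for every $s$-Ahlfors regular set $F$. If no nonzero horizontal vector is central, as in $\mathbb H^n$, then $E$ can be taken uniformly disconnected, and hence without flat points.*

Intrinsic Lipschitz graphs of codimension one are $s$-Ahlfors regular [FS], and intrinsic $C^1$ hypersurfaces are locally contained in such graphs. Thus the set in Theorem D is purely unrectifiable.

Theorem A is proved with the maximum principle and uses no singular integrals. Theorem D uses the fact that $K$ is not antisymmetric, so that a cluster of mass can exert a nonzero mean field on itself.

## 2. Preliminaries

We identify $G$ with a Euclidean space through exponential coordinates, and write $\|p\|=d(0,p)$. We use the following standard facts; see [BLU] for the potential theory.

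**(F1)** A locally integrable function on $G$ has an $L$-Lipschitz representative if and only if its distributional horizontal gradient is bounded by $L$. Distributional solutions of $\Delta u=0$ are smooth.

**(F2)** Off the origin, $\Gamma$ is smooth, positive and homogeneous of degree $2-Q$, and $\Gamma(p^{-1})=\Gamma(p)$. Consequently $|K(p,q)|\le C d(p,q)^{-s}$, and
$$|K(p,q)-K(p',q')|\le \frac{Ct}{d(p,q)^Q}\quad\text{if }\ d(p,p'),\,d(q,q')\le t\le \tfrac14d(p,q).\tag{1}$$

**(F3)** Continuous functions with $\Delta v\ge0$, called *subharmonic*, satisfy the strong maximum principle. The Dirichlet problem with continuous data is solvable on some bounded open neighbourhood of $0$ [B].

**(F4)** If $O$ is a nonempty proper open subset of $G$, then some open Euclidean ball in $O$ touches $\partial O$ at a point where some $X_i$ is not tangent to the ball. Otherwise Bony's invariance theorem [B, Théorème 2.1] would make $G\setminus O$ invariant under the flows of all the $X_i$, contradicting Chow's theorem.

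**(F5)** If $E$ is a Borel set of locally finite $\mathcal H^s$ measure and $h$ is a bounded Borel function, then for almost every $x\in E$,
$$\int_{E\cap B(x,r)}|h-h(x)|\,d\mathcal H^s=o(r^s).$$
This follows by applying the density theorems [Fe, 2.10.19] to the sets $\{x\in E:a<h(x)<b\}$ with $a,b$ rational.

The next lemma is essentially the representation theorem of [CM, CMT].

**Lemma 1.** *Let $E$ be compact with $\mathcal H^s(E)<\infty$. If $u$ is Lipschitz on an open set $D\supset E$ and harmonic in $D\setminus E$, then $\Delta u=h\,\mathcal H^s|_E$ in $D$ for a bounded Borel function $h$.*

*Proof.* Let $\varphi\in C_c^\infty(D)$. Cover $E\cap\operatorname{spt}\varphi$ by finitely many open balls $B_i$ of radii $r_i<\varepsilon$, with $\sum r_i^s\le C\mathcal H^s(E\cap\operatorname{spt}\varphi)+\varepsilon$. Take smooth functions $0\le\psi_i\le1$, equal to $1$ on $B_i$ and supported in $2B_i$, with $|\nabla\psi_i|\le C/r_i$. Put $\psi=1-\prod(1-\psi_i)$. Then
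$$|\langle\Delta u,\varphi\rangle|=\Big|\int\nabla u\cdot\nabla(\varphi\psi)\Big|\le C\operatorname{Lip}(u)\big(\|\varphi\|_\infty+\varepsilon\|\nabla\varphi\|_\infty\big)\sum r_i^s .$$
Letting $\varepsilon\to0$ shows that $\Delta u$ is a measure with $|\Delta u|\le C\operatorname{Lip}(u)\,\mathcal H^s|_E$. ∎

In the situation of Lemma 1, extend $u$ to an $L$-Lipschitz function on $G$ and set
$$E_0=\{x\in E:\ h(x)\neq0,\ \Theta_*(E,x)>0\}.$$
Theorem A follows at once from the following statement.

**Theorem A′.** *(1) If $E$ is uniformly disconnected, then $\mathcal H^s(E_0)=0$. (2) If $G=\mathbb H^n$, then almost every point of $E_0$ is a flat point of $E$.*

## 3. Tangent families

For a function $v$ on $G$ write
$$v_{q,r}(p)=\frac{v(q\,\delta_rp)-v(q)}{r},\qquad S(v)=\operatorname{spt}\Delta v.$$
Let $\mathrm{Lip}_L$ be the compact metrizable space of $L$-Lipschitz functions vanishing at $0$, with locally uniform convergence.

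A *tangent family* is a nonempty closed set $\mathcal F$ of subharmonic functions in some $\mathrm{Lip}_L$ such that every $v\in\mathcal F$ satisfies
$$0\in S(v),\qquad v_{q,r}\in\mathcal F\quad\text{for all }q\in S(v),\ r>0.$$
Subtracting a fixed $\ell_a$ from all members gives another tangent family.

**Lemma 2.** *Let $A\subset E_0$ be a Borel set of positive $\mathcal H^s$ measure. After possibly replacing $u$ by $-u$, there is a tangent family each of whose members is a limit of functions $u_{x_j,r_j}$ with $x_j\in A$ and $r_j\to0$.*

*Proof.* Put $\nu=h\,\mathcal H^s|_E$. By (F5), after shrinking $A$ and possibly changing sign, we may assume that $h>0$ on $A$ and that, for some $c,r_0>0$,
$$|\nu|(B(x,r))\ge cr^s\qquad(x\in A,\ r<r_0).\tag{2}$$
Let $\mathcal L\subset \mathrm{Lip}_L$ be the closed set of all limits described in the statement. Let $\mathcal F$ consist of the subharmonic $v\in\mathrm{Lip}_L$ with $0\in S(v)$ and
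$$v_{q,r}\in\mathcal L,\qquad \Delta v(B(q,r))\ge cr^s\qquad\text{for all }q\in S(v),\ r>0.\tag{3}$$
This set has the required invariance.

Suppose $v_j\in\mathcal F$ and $v_j\to v$. The positive measures $\Delta v_j$ converge weakly to $\Delta v$. So every $q\in S(v)\cup\{0\}$ is a limit of points $q_j\in S(v_j)$, and both conditions in (3) pass to the limit at $q$. In particular $0\in S(v)$. Thus $\mathcal F$ is closed.

To see that $\mathcal F$ is nonempty, use (F5) to choose $x\in A$ with $|\nu|(B(x,r)\setminus A)=o(r^s)$. Take a limit $v=\lim u_{x,r_j}$ with $r_j\to0$. On any fixed bounded set, for large $j$, $\Delta u_{x,r_j}$ is the measure $B\mapsto r_j^{-s}\nu(x\,\delta_{r_j}B)$. Hence $\Delta v$ is the weak limit of the corresponding rescalings of the positive measure $\nu|_A$.

Every $q\in S(v)\cup\{0\}$ is therefore a limit of points $q_j$ with $x_j=x\,\delta_{r_j}q_j\in A$. Then $v_{q,r}=\lim u_{x_j,rr_j}\in\mathcal L$, and (2) gives $\Delta v(B(q,r))\ge cr^s$. So $v\in\mathcal F$. ∎

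For a tangent family $\mathcal F$, define its set of *supporting slopes*
$$\mathcal P=\{a\in\mathbb R^m:\ v\ge\ell_a\text{ on $G$ for some }v\in\mathcal F\}.$$

**Lemma 3.** *The set $\mathcal P$ is compact and nonempty. Moreover, for $v\in\mathcal F$:*

*(a) If $v+\varphi$ has a local minimum at $q\in S(v)$ and $\varphi$ is smooth near $q$, then $-\nabla\varphi(q)\in\mathcal P$.*

*(b) Let $U$ be bounded and open, and let $H$ be continuous on $\overline U$ and harmonic in $U$. If $\min_{\overline U}(v-H)<\min_{\partial U}(v-H)$, then $\nabla H(q)\in\mathcal P$ for some $q\in U$.*

*Proof.* Every $a\in\mathcal P$ has $|a|\le L$, and $\mathcal P$ is closed because $\mathcal F$ is compact.

In (a), $\varphi_{q,r}\to\ell_{\nabla\varphi(q)}$ as $r\to0$. Any subsequential limit of $v_{q,r}$ belongs to $\mathcal F$ and lies above $\ell_{-\nabla\varphi(q)}$.

In (b), the minimum points form a nonempty compact subset of $U$. If this set missed $S(v)$, it would also be open by the strong maximum principle, which is impossible. Now apply (a).

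Finally, take $U\ni0$ as in (F3), and let $H$ be harmonic in $U$ with boundary values $v$. Then $v\le H$, and $v\not\equiv H$ because $0\in S(v)$. So (b) gives $\mathcal P\ne\emptyset$. ∎

**Proof of Theorem A′(1).** Suppose $\mathcal H^s(E_0)>0$, and take the family $\mathcal F$ given by Lemma 2.

Let $v=\lim u_{x_j,r_j}\in\mathcal F$. Every point of $S(v)$ is a limit of points of $\delta_{1/r_j}(x_j^{-1}E)$, since limits of harmonic functions are harmonic. If a connected subset of $S(v)$ contained points $p\ne q$, they would be joined by a chain in $S(v)$ with steps less than $\eta\, d(p,q)/2$. Approximating this chain would contradict the uniform disconnectedness of $E$.

Hence the closed set $S(v)$ is totally disconnected. It has topological dimension zero, so its complement is dense and connected [HW, Chapter IV].

Now let $a\in\mathcal P$, and choose $v\in\mathcal F$ with $v\ge\ell_a$. Then $v>\ell_a$ off $S(v)$. Otherwise the strong maximum principle would give $v\equiv\ell_a$, contrary to $0\in S(v)$.

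The point $0$ has a compact, relatively open neighbourhood in $S(v)$. So there is a bounded open set $U\ni0$ with $\partial U\cap S(v)=\emptyset$. For all $b$ near $a$, the function $v-\ell_b$ is positive on $\partial U$ and vanishes at $0$. Lemma 3(b) gives $b\in\mathcal P$.

Thus $\mathcal P$ is a nonempty, compact and open subset of $\mathbb R^m$, a contradiction. ∎

## 4. Flat tangents in the Heisenberg group

In this section we use coordinates $(x,y,\zeta,t)\in\mathbb R\times\mathbb R\times\mathbb R^{2n-2}\times\mathbb R$ on $\mathbb H^n$, with product
$$(x,y,\zeta,t)(x',y',\zeta',t')=\big(x+x',\,y+y',\,\zeta+\zeta',\,t+t'+xy'+\tfrac12J\zeta\cdot\zeta'\big).$$
Here $J$ is the standard skew-symmetric complex structure, and $\zeta$ is absent when $n=1$. Then $\nabla=(X,Y,Z)$, where
$$X=\partial_x,\qquad Y=\partial_y+x\partial_t,\qquad Z=\nabla_\zeta+\tfrac12J\zeta\,\partial_t .$$
The unitary rotations are isometric automorphisms that commute with $\Delta$ and the dilations. They act transitively on unit horizontal vectors.

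**Proposition 4.** *Every tangent family on $\mathbb H^n$ contains a function $\max(\ell_a,\ell_b)$ with $a\ne b$.*

We first treat a special case, using Caffarelli's argument for linear behaviour at a boundary point; compare [CS, Chapter 11].

**Lemma 5.** *The conclusion of Proposition 4 holds if some $v\in\mathcal F$ is nonnegative and vanishes on a nonempty open set.*

*Proof.* Let $O$ be the interior of $\{v=0\}$. It is a proper subset of $\mathbb H^n$, and $\partial O\subset S(v)$ by the strong maximum principle. Blow up $v$ at the point given by (F4). The touching ball becomes a vertical half-space. After a rotation we obtain a new $v\in\mathcal F$ with $v\ge0$ and $v=0$ on $\{x\le0\}$. In particular $v\le Lx^+$.

Put
$$\alpha=\limsup_{p\to0,\ x(p)>0}\frac{v(p)}{x(p)},$$
and take $r_j\to0$ such that $v_j=v_{0,r_j}\to v_\infty\in\mathcal F$. Then $0\le v_\infty\le\alpha x^+$. It suffices to show that $v_\infty=\alpha x^+$, because $0\in S(v_\infty)$ then forces $\alpha>0$.

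Suppose not. By the strong maximum principle, $v_\infty<\alpha x$ throughout $\{x>0\}$.

Write $z=(y,\zeta,t)$, with Euclidean norm $|z|$. Take a smooth function $0\le\chi(z)\le1$ that vanishes near $0$ and equals $1$ for $|z|\ge1$. For large $\Lambda$, the function
$$\beta=x+\Lambda x^2-\chi(z)$$
satisfies $\Delta\beta\ge0$ on $\{0\le x\le1,\ |z|\le1\}$. Choose $x_0>0$ with $x_0+\Lambda x_0^2\le1$, and let $U=\{0<x<x_0,\ |z|<1\}$. Then $\beta\le1$ on the face $x=x_0$, and $\beta\le0$ on the rest of $\partial U$.

There are numbers $\alpha_j\to\alpha$ with $v_j\le\alpha_jx$ on $\overline U$. There is also $\varepsilon>0$ such that $\alpha_jx-v_j\ge\varepsilon$ on the face $x=x_0$ for all large $j$. The maximum principle gives $\alpha_jx-v_j\ge\varepsilon\beta$ in $U$.

Since $\beta\ge x$ near $0$, and $\limsup v_j/x=\alpha$ at $0$, we get $\alpha\le\alpha_j-\varepsilon$. This is false for large $j$. ∎

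The next lemma is in the spirit of the principle that an extremal directional derivative forces differentiability (Fitzpatrick and Preiss; see [PS] for $\mathbb H^n$). Its test function is the cost function of the classical linear-quadratic control problem for the double integrator.

**Lemma 6.** *Let $w\ge0$ be Lipschitz on $\mathbb H^n$ with $w(0)=0$, and let $c,\varepsilon_0>0$. Assume:*

$(*)$ *whenever $\varphi$ is $\varepsilon_0$-Lipschitz on $\mathbb H^n$, $w+\varphi$ has a global minimum at $q$, and $\varphi$ is smooth near $q$, we have $X\varphi(q)\ge c|\nabla\varphi(q)|^2$.*

*Then, with $e=(1,0,0,0)$, we have $w(eg)\le C\|g\|^{3/2}$ for all $g$ near $0$.*

*Proof.* By continuity we may assume $g\neq0$. Let $\kappa=\|g\|$ be small; the constants below do not depend on $\kappa$. The left translate $W(p)=w(egp)$ also satisfies $(*)$. It vanishes at
$$p_0=g^{-1}e^{-1}=\big(-1+O(\kappa),\,O(\kappa),\,O(\kappa),\,O(\kappa^2)\big).$$
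We must estimate $W(0)$.

*The test function.* On $\{x<0\}$ put $\sigma=-x$, $\tau=t/x$, and
$$\Phi=y^2-3y\tau+3\tau^2+|\zeta|^2,\qquad \psi=\frac{\Phi}{c\sigma}+\kappa^2\sigma .$$
Note that $\Phi$ is comparable to $y^2+\tau^2+|\zeta|^2$. Since $X\tau=\tau/\sigma$ and $Y\tau=1$,
$$X\Phi=\frac{(6\tau-3y)\tau}{\sigma},\qquad Y\Phi=3\tau-y,\qquad Z\Phi=2\zeta+\frac{6\tau-3y}{2x}J\zeta .$$
As $J\zeta\perp\zeta$, it follows that
$$\sigma X\Phi+\Phi=(3\tau-y)^2+|\zeta|^2\le|Y\Phi|^2+|Z\Phi|^2 .$$
Therefore
$$X\psi=\frac{\sigma X\Phi+\Phi}{c\sigma^2}-\kappa^2<c|\nabla\psi|^2.\tag{4}$$

*Truncation.* Let $b=2\psi(p_0)$, so that $0<b\le C\kappa^2$, and let $\sigma_0=\kappa^{3/2}$. The set $\Sigma=\{\sigma\ge\sigma_0,\ \psi\le b\}$ is compact. On it, $\Phi/\sigma^2\le cb/\sigma_0\le C\kappa^{1/2}$, and hence
$$|\nabla\psi|\le C\Big(\frac{\sqrt\Phi}{\sigma}+\frac{\Phi}{\sigma^2}\Big)+\kappa^2\le C\kappa^{1/4}.$$
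Let $\chi(\sigma)$ be $0$ for $\sigma\le\sigma_0$, $1$ for $\sigma\ge2\sigma_0$, and affine in between. Define
$$\varphi=b-\chi(\sigma)(b-\psi)\ \text{ on }\Sigma,\qquad \varphi=b\ \text{ elsewhere}.$$
Then $0\le\varphi\le b$, and $\varphi$ is Lipschitz with constant at most $b/\sigma_0+C\kappa^{1/4}$. For small $\kappa$ this is less than $\varepsilon_0$.

*The minimum point.* The function $W+\varphi$ equals $b/2$ at $p_0$ and is at least $b$ off $\Sigma$. So it has a global minimum at some $q\in\Sigma$, where $W(q)<b$ and $\psi(q)<b$.

If $\sigma(q)>2\sigma_0$, then $\varphi=\psi$ near $q$, and (4) contradicts $(*)$. Hence $\sigma(q)\le2\sigma_0$, and $\Phi(q)\le2cb\sigma_0\le C\sigma_0^2$. At $q$ we therefore have $|x|,|y|,|\zeta|,|\tau|\le C\sigma_0$ and $|t|=|x\tau|\le C\sigma_0^2$. Thus $\|q\|\le C\sigma_0$, and
$$W(0)\le W(q)+C\sigma_0\le C\kappa^{3/2}.\qquad∎$$

**Proof of Proposition 4.** Suppose $\mathcal F$ contains no such function. Choose a closed Euclidean ball of positive radius that contains $\mathcal P$ and has a point $a\in\mathcal P$ on its boundary. After subtracting $\ell_a$ and rotating, we have, for some $c>0$,
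$$0\in\mathcal P\subset\{\xi:\ \xi_1\le-c|\xi|^2\}.\tag{5}$$

We claim that there is $\varepsilon_0>0$ such that
$$v\in\mathcal F,\quad v\ge v(q)-\varepsilon_0\,d(q,\cdot)\ \text{ on }\mathbb H^n\quad\Longrightarrow\quad q\in S(v).\tag{6}$$
Otherwise there are $v_j\in\mathcal F$ and $q_j\notin S(v_j)$ with $v_j\ge v_j(q_j)-d(q_j,\cdot)/j$. Let $p_j\in S(v_j)$ be nearest to $q_j$, and let $r_j=d(p_j,q_j)$. Along a subsequence, $(v_j)_{p_j,r_j}\to v\in\mathcal F$ and $\delta_{1/r_j}(p_j^{-1}q_j)\to q$, with $\|q\|=1$.

The function $v$ is harmonic in $B(q,1)$ and has a global minimum at $q$. It is therefore constant on this ball, whose closure contains $0$. So $v\ge0$ and $v$ vanishes on an open set. Lemma 5 now contradicts our assumption, and (6) is proved.

Since $0\in\mathcal P$, there is $w\in\mathcal F$ with $w\ge0$. By (6), Lemma 3(a) and (5), it satisfies $(*)$. Lemma 6 gives $w(e)=0$ and $w_{e,r}\to0$ as $r\to0$. By (6), $e\in S(w)$. Hence the zero function belongs to $\mathcal F$. This is impossible, since every member $v$ has $0\in S(v)$. ∎

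**Proof of Theorem A′(2).** Let $\mathcal W$ be the closed subset of $\mathrm{Lip}_L$ consisting of the functions $\pm\max(\ell_a,\ell_b)$, with $a=b$ allowed. By Lemma 2 and Proposition 4, each Borel set
$$\{p\in E_0:\ \operatorname{dist}(u_{p,r},\mathcal W)\ge1/k\ \text{ for all }r<1/k\}$$
is $\mathcal H^s$-null. So for almost every $p\in E_0$ there are $r_j\to0$ with $u_{p,r_j}\to v\in\mathcal W$.

If $p$ also satisfies (F5), the restrictions of $\mathcal H^s$ to $\delta_{1/r_j}(p^{-1}E)$ converge weakly to $\Delta v/h(p)$. This measure is nonzero because $\Theta_*(E,p)>0$. Hence $a\ne b$, and the measure is a positive multiple of Lebesgue measure on $\{\ell_{a-b}=0\}$. ∎

## 5. Proofs of the corollaries

**Proof of Corollary B.** By the results quoted in the introduction, the sets listed are non-removable, and sets with $\mathcal H^s(E)=0$ are removable. It remains to consider self-similar sets with $\dim E=s$ and $\mathcal H^s(E)>0$.

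For $x\in E$ and small $r$, the set $E\cap B(x,r)$ contains a similar copy of $E$ with ratio between $cr$ and $Cr$. Hence
$$\mathcal H^s(E\cap B(x,r))\ge(cr)^s\,\mathcal H^s(E).\tag{7}$$

Also $\mathcal H^s(E)<\infty$, by an argument of Falconer [Fa]. Given $N$ disjoint balls of radius $r$ centred on $E$, the corresponding similarities generate a separated self-similar subset of $E$ of dimension at least $\log N/\log(1/(cr))$. Thus $N\le(cr)^{-s}$, and so $E$ can be covered by at most $(cr)^{-s}$ balls of radius $2r$.

A separated self-similar set is uniformly disconnected, because each cylinder lies at a distance from the rest of $E$ that is at least a fixed multiple of the diameter of its parent. So Theorem A(1) gives the second assertion.

For the first, suppose $E\subset\mathbb H^n$ is not removable. By Theorem A(2) it has a flat point $x$, with scales $r_j$ and hyperplane $V$. The set $\delta_{1/r_j}(x^{-1}E)\cap B(0,1)$ contains $g_j(E)$, where $g_j$ is a similarity with ratio in $[c,C]$. A subsequence of the $g_j$ converges to a similarity $g$. By (7), $g(E)$ lies in the support of the limit measure, which is $V$. So $E$ lies in the vertical hyperplane $g^{-1}(V)$. ∎

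**Proof of Corollary C.** The measure $\mu$ is comparable to $\mathcal H^s|_{\operatorname{spt}\mu}$. If the conclusion fails, there is a compact set $F$ of non-flat points with $\mu(F)>0$. The Riesz transform is bounded on $L^2(\mu|_F)$, so $F$ is not removable, by [CLZ, Theorem 1.3] as quoted above.

By (F5), $F$ and $\operatorname{spt}\mu$ have the same lower density and the same blow-up measures at almost every point of $F$. Theorem A(2) then shows that $F$ is removable, a contradiction. ∎

## 6. Proof of Theorem D

Until Section 6.5, assume that no nonzero horizontal vector is central.

We build a Cantor set by feedback. The children of each cell are arranged so that, on average, their mutual field opposes the field from outside the cell. When the outside field approaches a fixed bound, we lower the density of the cell so that the bound cannot be crossed. The restoring drift makes low densities rare, which keeps $\mathcal H^s$ finite.

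Jaye and Nazarov [JN] built Cantor sets adapted to a different, planar kernel by exploiting a vanishing self-field. Here we need the self-field to have nonzero mean.

### 6.1. Clusters with a prescribed drift

**Lemma 7.** *There are $\gamma,c_0,C_0>0$ such that the following holds for all large $N$. For every $M\in\mathbb R^m$ there are points $p_1,\dots,p_N\in B(0,1/2)$, with mutual distances at least $\rho=c_0N^{-1/Q}$, such that the vectors $f_i=\frac1N\sum_{j\ne i}K(p_i,p_j)$ satisfy*
$$|f_i|\le C_0,\qquad \frac1N\sum_i M\cdot f_i\le-2\gamma|M|,$$
*and $\frac1N\sum_{j\ne i}d(p_i,p_j)^{-s}\le C_0$ for every $i$.*

*Proof.* Fix a unit vector $a$ and put $V=\sum a_iX_i$. By the symmetry of $\Gamma$,
$$a\cdot\big(K(p,0)+K(0,p)\big)=\frac{d}{dt}\Big|_{t=0}\Gamma\big(\exp(-tV)\,p\,\exp(tV)\big).$$
Suppose this vanished for all $p\ne0$. Then $\Gamma$ would be constant along the polynomial curves $t\mapsto\exp(-tV)\,p\exp(tV)$. The level sets of $\Gamma$ are bounded, so these curves would be constant and $V$ would be central. Hence the expression is nonzero for some $p$.

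For bounded $\Omega$ put $I(\Omega)=\int_\Omega\int_\Omega K$. This integral converges absolutely. If $\Omega_1,\Omega_2$ are small disjoint Euclidean balls around $0$ and $p$, then
$$a\cdot\big(I(\Omega_1\cup\Omega_2)-I(\Omega_1)-I(\Omega_2)\big)\ne0.$$
So one of these three sets, call it $\Omega$, has $a\cdot I(\Omega)\ne0$.

The automorphism $\delta_{-1}$, which acts by $(-1)^j$ on the $j$th layer, preserves $\Delta$, Lebesgue measure and $\Gamma$. It changes the sign of $\nabla\Gamma$. Applying it if necessary, and then a dilation, we may assume that $a\cdot I(\Omega)<0$ and $\Omega\subset B(0,1/2)$.

By compactness of the unit sphere, there are $\gamma>0$ and finitely many such sets $\Omega$ with the following property: for each $M\in\mathbb R^m$, one of them satisfies
$$M\cdot I(\Omega)/|\Omega|^2\le-3\gamma|M|.\tag{8}$$

We now discretize these sets. Let $\mathcal Z$ be the set of points with integer exponential coordinates, in a basis adapted to the layers. If $p\ne q$ lie in $\mathcal Z$, then in the first layer where they differ, the component of $p^{-1}q$ is a nonzero integer vector. So $\mathcal Z$ is uniformly separated for $d$.

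The sets $\Omega\cap\delta_{1/j}\mathcal Z$ have $(|\Omega|+o(1))j^Q$ points and equidistribute in $\Omega$. Given $N$, take the least $j$ for which there are at least $N$ points, and discard the $o(N)$ surplus points. The remaining points are $c_0N^{-1/Q}$-separated and still equidistribute.

By comparing volumes, a ball of radius $t\ge\rho$ contains at most $CNt^Q$ of these points. Summing over dyadic annuli gives
$$\frac1N\sum_{j:\ 0<d(p_i,p_j)\le t}d(p_i,p_j)^{-s}\le Ct .$$
This proves the two bounds by $C_0$. It also controls the terms near the diagonal, so equidistribution gives $\frac1N\sum_if_i\to I(\Omega)/|\Omega|^2$. Since there are only finitely many sets $\Omega$, (8) finishes the proof. ∎

### 6.2. The construction

Put $C_1=C_0+\gamma$, $R=500\,C_1^2/\gamma$ and $\lambda=N^{-1/s}$. Since $s<Q$, we have $\lambda/\rho\to0$ as $N\to\infty$. We fix $N$ so large that $\lambda$ and $\lambda/\rho$ are as small as required below. The constants $C$ in this subsection do not depend on $N$.

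To each word $w\in\{1,\dots,N\}^k$ we attach a centre $c_w$. The centres of generation $k$ determine a field $M_w$, a density $\theta_w$ and a radius $r_w$ by
$$M_w=N^{-k}\sum_{|w'|=k,\ w'\ne w}K(c_w,c_{w'}),\qquad \theta_w=1-\frac{|M_w|^2}{R^2},\qquad \theta_w\,r_w^s=N^{-k}.\tag{9}$$
For the empty word take $c_\emptyset=0$, so that $M_\emptyset=0$ and $\theta_\emptyset=r_\emptyset=1$. Given generation $k$, let $p_i^w$ and $f_i^w$ be the points and vectors of Lemma 7 for $M=M_w$, and set
$$c_{wi}=c_w\,\delta_{r_w}(p_i^w).$$
Let $B_w$ be the closed ball with centre $c_w$ and radius $r_w$.

We prove by induction that $\theta_w>0$, so that the construction continues, and that
$$M_{wi}=M_w+\theta_wD_{wi},\qquad\text{where } |D_{wi}-f_i^w|\le\gamma.\tag{10}$$

**Consequences of (10).** Suppose $\theta_w>0$ and (10) holds. Then $|M_w|<R$ and $|D_{wi}|\le C_1$. Hence $\theta_{wi}=\theta_w(1+\xi_{wi})$, where
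$$\xi_{wi}=-\frac{2M_w\cdot D_{wi}+\theta_w|D_{wi}|^2}{R^2},\qquad|\xi_{wi}|\le\frac{3C_1}{R}\le\frac12.\tag{11}$$
It follows that
$$\theta_{wi}\ge\theta_w/2>0,\qquad \lambda/2\le r_{wi}/r_w\le2\lambda.\tag{12}$$
Since $\lambda$ and $\lambda/\rho$ are small,
$$B_{wi}\subset B(c_w,\tfrac34r_w),\qquad d(B_{wi},B_{wj})\ge\tfrac12r_w\,d(p_i^w,p_j^w)\ge\tfrac12\rho\, r_w\quad(i\ne j).\tag{13}$$

**The inductive step.** Assume (10) for all parents of length less than $k$. Fix $w$ of length $k$ and a point $p\in B_w$. For each other word $w'$ of length $k$, let $\nu_{w'}$ be any positive measure of mass $N^{-k}$ on $B_{w'}$. We claim that
$$\Big|\sum_{w'\ne w}\int K(p,q)\,d\nu_{w'}(q)-M_w\Big|\le\gamma\,\theta_w.\tag{14}$$

Group the words $w'$ by their longest common prefix $a$ with $w$, of length $l<k$. Say $w$ begins with $ai$ and $w'$ begins with $aj$, where $j\ne i$. By (12) and (13),
$$r_w,\ r_{w'}\le(2\lambda)^{k-l}r_a,\qquad d(c_w,c_{w'})\ge\tfrac12r_a\,d(p_i^a,p_j^a).$$
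As $\lambda/\rho$ is small, (1) applies. The words beginning with $aj$ carry total mass $N^{-l-1}$. So this group contributes to the left side of (14) at most
$$C(2\lambda)^{k-l}\,r_a^{1-Q}N^{-l}\cdot\frac1N\sum_{j\ne i}d(p_i^a,p_j^a)^{-Q}\le\frac{C}{\rho}(2\lambda)^{k-l}\theta_a\le\frac C\rho(4\lambda)^{k-l}\theta_w .$$
Here we used (9), Lemma 7 and (12). The sum over $l<k$ is at most $C(\lambda/\rho)\theta_w$, which proves (14) by the choice of $N$.

Now apply (14) with $p=c_{wi}$, and with $\nu_{w'}$ giving mass $N^{-k-1}$ to each point $c_{w'j}$. The remaining terms of $M_{wi}$ come from the siblings of $wi$. By homogeneity their sum is
$$N^{-k-1}\sum_{j\ne i}K(c_{wi},c_{wj})=N^{-k}r_w^{-s}f_i^w=\theta_wf_i^w .$$
This proves (10) and completes the induction.

Define
$$E=\bigcap_k\bigcup_{|w|=k}B_w,$$
and let $\mu$ be the probability measure on $E$ with $\mu(B_w)=N^{-|w|}$.

### 6.3. The Hausdorff measure is finite

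We use a Foster–Lyapunov drift estimate for
$$m_k=N^{-k}\sum_{|w|=k}\theta_w^{-2}.$$
By Lemma 7 and (10), $\frac1N\sum_iM_w\cdot D_{wi}\le-\gamma|M_w|$.

Suppose first that $|M_w|\ge R/2$. Then (11) gives $\frac1N\sum_i\xi_{wi}\ge\gamma/R-C_1^2/R^2$. Since $(1+\xi)^{-2}\le1-2\xi+48\xi^2$ for $|\xi|\le1/2$,
$$\frac1N\sum_i\theta_{wi}^{-2}\le\theta_w^{-2}\Big(1-\frac{2\gamma}R+\frac{434\,C_1^2}{R^2}\Big)\le\Big(1-\frac\gamma R\Big)\theta_w^{-2}.$$
If instead $|M_w|<R/2$, then $\theta_{wi}\ge3/8$, so $\theta_{wi}^{-2}\le8$.

Hence $m_{k+1}\le(1-\gamma/R)m_k+8$. As $m_0=1$, we get $m_k\le8R/\gamma$ for all $k$.

Let $A\subset E$ be compact, and let $A_k$ be the union of the balls of generation $k$ that meet $A$. By (9) and the Cauchy–Schwarz inequality,
$$\sum_{|w|=k,\ B_w\cap A\ne\emptyset}r_w^s=\sum_{|w|=k,\ B_w\cap A\ne\emptyset}N^{-k}\theta_w^{-1}\le m_k^{1/2}\mu(A_k)^{1/2}.$$
Letting $k\to\infty$ gives $\mathcal H^s(A)\le C\mu(A)^{1/2}$. Therefore
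$$\mathcal H^s(E)<\infty,\qquad \mathcal H^s|_E\ll\mu.\tag{15}$$

### 6.4. The set is non-removable and purely unrectifiable

Let $u(p)=\int\Gamma(q^{-1}p)\,d\mu(q)$. Then $\Delta u=-\mu$. Since $\nabla\Gamma$ is locally integrable, the distributional horizontal gradient of $u$ is the locally integrable function $\int K(p,q)\,d\mu(q)$. We bound it for $p\notin E$.

If $p\notin B_\emptyset$, then $d(p,E)\ge1/4$ and the bound is clear. Otherwise, let $w$ be the longest word with $p\in B_w$. By (14),
$$\Big|\int_{E\setminus B_w}K(p,q)\,d\mu(q)\Big|\le|M_w|+\gamma\le R+\gamma.$$
The point $p$ lies in no $B_{wi}$. So (12) and (13) give $d(p,E\cap B_w)\ge\min_ir_{wi}/4\ge\lambda r_w/8$, and
$$\Big|\int_{B_w}K(p,q)\,d\mu(q)\Big|\le CN^{-|w|}(\lambda r_w)^{-s}=CN\theta_w\le CN.$$

By (15), $E$ is Lebesgue-null. By (F1), $u$ has a Lipschitz representative on $G$. It is harmonic off $E$, and $\Delta u\ne0$. **Thus $E$ is not removable.**

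Lemma 1 gives $-\mu=h\,\mathcal H^s|_E$. Hence $\mathcal H^s(E)>0$, and (15) shows that $h\ne0$ almost everywhere on $E$.

Next, $E$ is uniformly disconnected. Given $p\ne q$ in $E$, let $w$ be the longest word with $p,q\in B_w$. A chain in $E$ from $p$ to $q$ must leave the ball $B_{wi}$ that contains $p$. By (13), applied to $w$ and its prefixes, the chain has a step of length at least $\rho r_w/2\ge\rho\,d(p,q)/4$. The chain argument of Section 3 also shows that every blow-up measure of $E$ has totally disconnected support, so $E$ has no flat points.

Theorem A′(1) now gives $\Theta_*(E,x)=0$ for almost every $x\in E$.

Finally, let $F$ be $s$-Ahlfors regular. By (F5), at almost every $x\in E\cap F$ we have $\Theta_*(F,x)\le\Theta_*(E,x)=0$. Hence $\mathcal H^s(E\cap F)=0$.

### 6.5. General non-abelian groups

Split off the space of central horizontal vectors orthogonally. This gives $G=G'\times\mathbb R^k$ and $\Delta=\Delta_{G'}+\Delta_{\mathbb R^k}$, where $G'$ is non-abelian and has no nonzero central horizontal vector. Let $E'\subset G'$ and $u'$ be the set and the function constructed above, and put $E=E'\times[0,1]^k$.

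Covering products by sets of the form $A\times I$, where $I$ is a cube of side $\operatorname{diam}A$, gives
$$\mathcal H^s|_E\le C\,\big(\mathcal H^{s-k}|_{E'}\big)\times\mathcal L^k .$$
So $\mathcal H^s(E)<\infty$ and $\Theta_*(E,\cdot)=0$ almost everywhere on $E$. As before, $E$ meets every $s$-Ahlfors regular set in a null set.

Let $u(p,z)=u'(p)$, and choose $\chi\in C_c^\infty(G'\times(0,1)^k)$ with $\chi\Delta u\ne0$. The function $f=2\nabla\chi\cdot\nabla u+u\Delta\chi$ is bounded and compactly supported. Hence
$$\tilde u(p)=\chi(p)u(p)+\int_G\Gamma(q^{-1}p)f(q)\,dq$$
is Lipschitz on $G$. Its sub-Laplacian is $\chi\Delta u$, which is nonzero and supported in $E$. So $E$ is not removable, and $\mathcal H^s(E)>0$ by Lemma 1. This proves Theorem D. ∎

## 7. What remains open

Corollary C gives flatness along a sequence of scales, which is weaker than rectifiability. The set in Theorem D is not Ahlfors regular, and I do not claim that the Riesz transform is $L^2$-bounded on it. So the David–Semmes problem in $\mathbb H^n$ is not settled here. Neither is the question whether every purely unrectifiable set of finite measure and positive lower density is removable.
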